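\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\ep}{\varepsilon}
\newcommand{\rb}{\bar r}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\begin{document}

\begin{frontmatter}
\title{The law of motion of spiral waves for the complex Ginzburg-Landau equation in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the motion of finitely many spiral waves for the complex Ginzburg-Landau equation
\(u_t=\Delta u+\ep^{-2}(1+iq)(1-|u|^2)u\) in a bounded planar domain with the Neumann boundary condition.
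For \(q=0\) the equation is a gradient flow and the motion of its vortices is well understood.
For \(q\neq0\) the vortices become spirals, whose laws of motion have been obtained by formal asymptotics.
We prove the law of motion for well-prepared data when \(q|\log\ep|\to\tau\in(0,\pi/2)\), and also up to and including the critical window \(\pi/(2q)-|\log\ep|=O(1)\), where the motion is governed by the ground state of a Laplacian with point interactions.
The equation is treated as a gradient flow with a non-monotone perturbation, whose cumulative effect over all scales is controlled by a maximum principle.
\end{abstract}
\end{frontmatter}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
This paper is devoted to the motion of the zeros of solutions to the following problem for the complex Ginzburg-Landau equation.
\begin{equation}
\tag*{(CGL)}
\left\{
\begin{aligned}
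&\partial_tu=\Delta u+\frac{1+iq}{\ep^2}(1-|u|^2)u&&\mbox{in}\ \Omega\times(0,\infty),\\
&\partial_{\bf n}u=0&&\mbox{on}\ \partial\Omega\times(0,\infty),\\
&u(\cdot,0)=u_0&&\mbox{in}\ \Omega.
\end{aligned}
\right.
\end{equation}
Here \(\Omega\subset\R^2\) is a smooth bounded domain, \(u\) is complex valued and \(\ep>0\) is small.
The real number \(q\) is called the twist.
Complex conjugation changes its sign, so we take \(q>0\).
Solutions exist for all time, because \(|u|\) is bounded by the maximum principle.

The equation describes an oscillatory medium near a Hopf bifurcation, in a container of size \(1/\ep\).
Its best known planar patterns are spiral waves, which rotate around the zeros of \(u\).
How several spirals move under the influence of each other and of the boundary is a classical question in pattern formation (Aranson \& Kramer \cite{AK}).

The case without twist has a well developed theory.
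Neu \cite{Ne} predicted that the zeros follow the gradient flow of a Coulomb energy on the time scale \(|\log\ep|\), and this was proved by Lin \cite{Li} and Jerrard \& Soner \cite{JS}.
Kurzke, Melcher, Moser \& Spirn \cite{KMMS} and Miot \cite{Mi} allowed a complex factor in front of \(\partial_tu\).
Mean field limits were obtained by Serfaty \cite{Se}, and Schr\"odinger vortex filaments were recently constructed by del Pino,Juneman, Musso \& Wei \cite{PJMW}.
In all these equations the Ginzburg-Landau energy is conserved or decreasing.

For \(q\neq0\) this energy is no longer a Lyapunov functional, and much less has been proved.
A single rigidly rotating spiral was constructed by Kopell \& Howard \cite{KH}.
Hagan's formula \cite{Ha} for its wavenumber, of order \(q^{-1}e^{-\pi/(2q)}\), was justified by Aguareles, Baldom\'a \& Seara \cite{ABS}.
Sandstede \& Scheel \cite{SS} developed a spectral and robustness theory for a single spiral.
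The interaction of spirals was analyzed formally by Pismen \& Nepomnyashchy \cite{PN} among others, and systematically by Aguareles, Chapman \& Witelski \cite{ACW1,ACW2}.
The latter found by matched asymptotics a ``near-field'' law for \(q|\log\ep|<\pi/2\) and a ``canonical'' law for \(q|\log\ep|\approx\pi/2\).
To our knowledge, no proof of either law has been given.

Our purpose is to prove the leading order law of motion in both regimes and in the transition between them, for any number of spirals of degree \(\pm1\) in any smooth bounded domain.
Kuroda \& \^Otani \cite{KO} view the equation as a real parabolic flow with skew-symmetric and non-monotone perturbations.
As in their fixed point argument, we construct the core of a spiral by freezing the perturbation and applying Schauder's theorem.
We then control deviations from the core by an energy estimate for the unperturbed flow.

A further argument is needed outside the core.
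The twist has an effect of order \(q\) on each dyadic annulus, but there are about \(1/q\) such annuli, so it cannot be absorbed.
As in \cite{PN,ACW1}, we linearize the phase equation by the Cole-Hopf transformation.
The first angular mode then solves a complex Bessel-type equation forced by the unknown velocity of the spiral.
The main observation is that one first order operator removes the velocity and at the same time makes the equation real, so that the maximum principle applies.
Factorizations of this kind are familiar from wave maps \cite{RS}.
The use of nondegeneracy through a compactness argument is also standard for vortices (see \cite{PKM}).

The paper is organized as follows.
Section 2 fixes the notation and ends with our results on the persistence of spirals (Theorem \ref{T1}), their motion (Theorem \ref{T2}) and the emitted waves (Theorem \ref{T3}).
Section 3 treats two auxiliary equations for the core.
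A priori estimates are derived in Section 4, and the proof of Theorem \ref{T1} is completed in Section 5.
Theorems \ref{T2} and \ref{T3} are proved in Sections 6 and 7.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
We identify \(\mathbb C\) with \(\R^2\) and write \((u,v)=\Re(u\bar v)\) and \(\nabla^\perp=(-\partial_2,\partial_1)\).
We fix a smooth function \(\xi:[0,\infty)\to[0,1]\) equal to \(1\) on \([0,1]\) and to \(0\) on \([2,\infty)\).
The following facts are known.
\begin{itemize}
\item[(V1)] (\cite{CEQ,HH})
The equation \(\Delta U+(1-|U|^2)U=0\) in \(\R^2\) has a unique solution \(U=f(r)e^{i\theta}\) with \(f\geq0\), \(f(0)=0\), \(f(\infty)=1\).
As \(r\to\infty\), we have \(1-f^2=r^{-2}+O(r^{-4})\) and \(f',f''=O(r^{-3})\).
\item[(V2)] (\cite{Mir,PFK})
The operator \(\cL z:=\Delta z+(1-|U|^2)z-2(U,z)U\) satisfies \(\int(\cL z,z)\,dy\leq0\) for all \(z\in C_c^\infty(\R^2;\mathbb C)\).
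\item[(V3)] (\cite[Chapter 3]{PR}, \cite{PFK})
The bounded solutions of \(\cL z=0\) in \(\R^2\) are the real linear combinations of \(Z_0:=iU\), \(Z_1:=\partial_1U\), \(Z_2:=\partial_2U\).
\end{itemize}
We also use, after rescaling, the standard local estimate for parabolic equations (see \cite{Lie}).
\begin{itemize}
\item[(P)]
Let \(|\partial_tv-\Delta v|\leq C(|v|+|\nabla v|)+F\) on \(B_2\times I\), where \(I=[t-1,t]\cap[0,\infty)\).
Then
\[
\|v(t)\|_{C^1(B_1)}\leq C'\Bigl(\sup_I\|v\|_{L^2(B_2)}+\sup F+\|v(0)\|_{C^1(B_2)}\Bigr),
\]
where the last term is needed only if \(t<1\).
The same holds up to a smooth boundary with the homogeneous Dirichlet or Neumann condition.
A family with bounded right-hand side is precompact in \(C_tC^1_x\) on smaller cylinders away from \(t=0\).
It is precompact up to \(t=0\) if the initial values tend to zero in \(C^1\).
\end{itemize}

Put
\[
c_*:=\lim_{r\to\infty}\Bigl(\int_0^r(f^2+t^2f'^2)\frac{dt}{t}-\log r\Bigr).
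\]
The core of a spiral is given by the next proposition, which is proved in Section 3.

\begin{Prop}[Spiral core]\label{core}
There are constants \(\Lambda_0\geq2\) and \(C\) with the following property.
For small \(q>0\) and \(R_q:=e^{\pi/(2q)-\Lambda_0}\), the equation
\begin{equation}
\tag*{(AE)}
\Delta S+(1+iq)(1-|S|^2)S=0\quad\mbox{in}\ B_{R_q}
\end{equation}
has a smooth solution \(S=\rho(r)e^{i(\theta+\chi(r))}\), and there is a number \(c_q\) with \(|c_q|\leq\Lambda_0-2\), such that:
\begin{enumerate}
\item \(S\to U\) in \(C^\infty_{\rm loc}(\R^2)\) and \(c_q\to c_*\) as \(q\to0\);
\item \(C^{-1}\min\{r,1\}\leq\rho\leq1\), and \(|1-\rho|+|\rho'|+|\rho''|\leq Cr^{-7/4}\) for \(r\geq1\);
\item \(\Pi:=\chi-q\log\rho-q^{-1}\log\cos(q(\log r+c_q))\) satisfies \(r|\Pi'|+r^2|\Pi''|\leq Cr^{-1/2}\) for \(r\geq1\).
\end{enumerate}
\end{Prop}

We write \(\ell:=|\log\ep|\) and assume that \(q=q(\ep)\) satisfies, as \(\ep\to0\),
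\begin{equation}\label{regime}
q\ell\to\tau\in\Bigl(0,\frac\pi2\Bigr],\qquad
\frac{\pi}{2q}-\ell-c_*\to\Lambda\in(-\infty,+\infty].
\end{equation}
The near-field regime is \(\tau<\pi/2\), which forces \(\Lambda=+\infty\).
The canonical regime is \(\Lambda\in\R\), which forces \(\tau=\pi/2\).

Fix \(n\geq1\) and \(d_1,\dots,d_n\in\{\pm1\}\).
Let \(\mathcal C\) be the set of all \(a=(a_1,\dots,a_n)\in\Omega^n\) with distinct entries, and put \(\theta_j:=\arg(x-a_j)\).
Let \(\Theta^0(\cdot;a)\) be the sum of \(\sum_jd_j\theta_j\) and the harmonic function of mean zero for which \(\partial_{\bf n}\Theta^0=0\).
Near \(a_j\) we write
\[
\Theta^0=d_j\theta_j+\alpha_j^*(a)+\vartheta_j(x;a),\qquad\vartheta_j(a_j;a)=0,
\]
where \(\vartheta_j\) is harmonic and \(\alpha_j^*(a)\in\R/2\pi\mathbb Z\).

Next we define a function \(G(\cdot;a)\) with \(\partial_{\bf n}G=0\) and numbers \(\beta_j>0\).
If \(\Lambda=+\infty\), we set
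\begin{equation}\label{G1}
-\Delta G=2\pi\sum_j\delta_{a_j}-\frac{2\pi n}{|\Omega|},\qquad\beta_j=1.
\end{equation}
If \(\Lambda\in\R\), we require that for some \(\mu>0\)
\begin{equation}\label{G2}
(-\Delta+\mu)G=2\pi\sum_j\beta_j\delta_{a_j},\qquad
G=\beta_j(\Lambda-\log|x-a_j|)+o(1)\ \ \mbox{as}\ x\to a_j.
\end{equation}
This is the ground state of a Laplacian with point interactions \cite{AGHH}.

Problem \eqref{G2} determines \(\mu\) uniquely and \(G>0\) up to a factor.
Indeed, let \(\mathcal G_\mu(x,y)\) be \(2\pi\) times the Neumann Green function of \(-\Delta+\mu\).
Let \(\mathsf M\) be the symmetric matrix with entries \(\mathcal G_\mu(a_i,a_j)>0\) for \(i\neq j\) and \(\lim_{x\to a_j}(\mathcal G_\mu(x,a_j)+\log|x-a_j|)\) for \(i=j\).
Then \eqref{G2} means \(\mathsf M\beta=\Lambda\beta\).
By the Perron-Frobenius theorem, the largest eigenvalue of \(\mathsf M\) is simple and is the only one with a positive eigenvector.
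Its derivative in \(\mu\) is negative, because \(-2\pi\partial_\mu\mathsf M\) is the Gram matrix of the functions \(\mathcal G_\mu(\cdot,a_j)\).
It tends to \(+\infty\) as \(\mu\to0\), and it equals \(-\frac12\log\mu+O(1)\) as \(\mu\to\infty\).
The claim follows, and \(\mu\) and \(\beta_i/\beta_j\) are smooth in \(a\).

In both cases \(G_j:=G/\beta_j+\log|x-a_j|\) is of class \(C^1\) near \(a_j\).
We define a smooth vector field \(\cV\) on \(\mathcal C\) by
\begin{equation}\label{law}
\cV_j(a):=-2d_j\,\nabla^\perp\bigl(\cot\tau\;\vartheta_j+G_j\bigr)(a_j).
\end{equation}

We now describe the initial data.
Fix a compact set \(\cK\subset\mathcal C\) and an interior point \(a^0\) of \(\cK\).
Fix \(r_0\in(0,1)\) with \(\log r_0<\Lambda+c_*-\Lambda_0\), so small that the discs \(B_{3r_0}(a_j)\) are disjoint and contained in \(\Omega\) for all \(a\in\cK\).
Let \(\rb=\rb(x;a)\) be a fixed smooth nondecreasing function of \(r=\min_j|x-a_j|\), equal to \(r\) for \(r\leq r_0/2\) and to \(r_0\) for \(r\geq2r_0\).
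Then \(\rb/\ep<R_q\) for small \(\ep\), and we put
\[
\Theta:=\Theta^0-\sum_j\xi\Bigl(\frac{|x-a_j|}{r_0}\Bigr)\vartheta_j,\qquad
u_*(x;a):=\rho(\rb/\ep)\,e^{i\chi(\rb/\ep)}e^{i\Theta}.
\]
Thus \(u_*\) is an exact stationary spiral in each disc \(B_{r_0/2}(a_j)\).
Fix \(K_0>0\).
We call \(u_0\in C^2(\overline\Omega)\) \emph{well-prepared} if \(\partial_{\bf n}u_0=0\) and \(u_0=e^{i\psi_0}(u_*(\cdot;a^0)+w_0)\), where \(\psi_0\) is real and
\begin{equation}\label{wp}
|\nabla\psi_0|\leq K_0\tan\Bigl(q\log\Bigl(2+\frac{\rb}{\ep}\Bigr)\Bigr),\qquad
\frac{|w_0|}{\ep}+|\nabla w_0|\leq K_0\,q\Bigl(1+\frac{\rb}{\ep}\Bigr)^{-1/2}.
\end{equation}
For instance, \(u_*(\cdot;a^0)\) is well-prepared.
No smallness of the phase perturbation \(\psi_0\) is required away from the centres.

Our first result says that the spirals survive, with no restriction on time, as long as their centres stay in \(\cK\).

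\begin{Thm}[Persistence and alternative]\label{T1}
Assume \eqref{regime}.
There are \(\ep_0,C>0\) such that the following holds for \(\ep<\ep_0\) and every solution \(u\) of (CGL) with well-prepared datum.
There exist \(T_\ep\in(0,\infty]\) and a Lipschitz curve \(a^\ep:[0,T_\ep)\to\cK\) with \(a^\ep(0)=a^0\) such that:
\begin{enumerate}
\item \(u(\cdot,t)\) has exactly \(n\) zeros, and the \(j\)-th one has degree \(d_j\) and lies within \(C\ep^2\) of \(a_j^\ep(t)\);
\item \(|\dot a^\ep|\leq Cq\);
\item either \(T_\ep=\infty\), or \(a^\ep(t)\) tends to a point of \(\partial\cK\) as \(t\uparrow T_\ep\).
\end{enumerate}
\end{Thm}

The main result identifies the motion.

\begin{Thm}[Law of motion]\label{T2}
In the setting of Theorem \ref{T1}, suppose that the solution of
\[
\frac{da}{ds}=\cV(a),\qquad a(0)=a^0,
\]
stays in the interior of \(\cK\) for \(0\leq s\leq T\).
Then \(T_\ep>T/q\) for small \(\ep\), and
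\[
\lim_{\ep\to0}\ \sup_{0\leq s\leq T}|a^\ep(s/q)-a(s)|=0.
\]
\end{Thm}

The spirals also select the wave vector and the frequency in the rest of the domain.

\begin{Thm}[Wave vector and frequency]\label{T3}
In the setting of Theorem \ref{T1}, let \(t_\ep<T_\ep\), \(t_\ep\to\infty\) and \(a^\ep(t_\ep)\to a\).
Write locally \(u=|u|e^{i\phi}\) and put \(\omega_\ep:=\phi(\cdot,t_\ep)-\phi(\cdot,t_\ep-1)\).
Then the following limits hold locally uniformly in \(\overline\Omega\setminus\{a_1,\dots,a_n\}\).
\begin{enumerate}
\item If \(\Lambda=+\infty\), then
\[
\cos(q\ell)\nabla\phi(\cdot,t_\ep)\to\cos\tau\,\nabla\Theta^0+\sin\tau\,\nabla G,\qquad
\cos(q\ell)\,\omega_\ep\to\frac{2\pi n\sin\tau}{|\Omega|}.
\]
\item If \(\Lambda\in\R\), then \(q\nabla\phi(\cdot,t_\ep)\to\nabla\log G\) and \(q\,\omega_\ep\to\mu\).
\end{enumerate}
\end{Thm}

For small \(\tau\) we have \(q\cot\tau\approx1/\ell\), so the first term of \eqref{law} reproduces the vortex law of \cite{Ne,Li,JS}.
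This term disappears at \(\tau=\pi/2\).
The second term is created by the twist.
For one spiral of degree one in the unit disc and \(\Lambda=+\infty\), the law reads
\[
\frac{da}{ds}=\frac{2\cot\tau-2i(2-|a|^2)}{1-|a|^2}\,a.
\]
We do not treat a complex diffusion coefficient, collisions, data outside the class \eqref{wp}, or the limit \(\Lambda=-\infty\).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Auxiliary Equations}
In this section we solve (AE) and prove a Liouville theorem for the linearized equation without twist.

\begin{proof}[Proof of Proposition \ref{core}]
We put \(\chi=-\int_0^r\kappa\,dt/t\).
Then it suffices to solve
\begin{equation}\label{ode}
\rho''+\frac{\rho'}{r}-\frac{1+\kappa^2}{r^2}\rho+(1-\rho^2)\rho=0,\qquad
\kappa=\mathcal I[\rho]:=\frac{q}{\rho^2}\int_0^rt\rho^2(1-\rho^2)\,dt.
\end{equation}
Until \(\Lambda_0\) is chosen we only use \(R_q\geq30\), and constants do not depend on \(q\) or \(\Lambda_0\).

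We first solve a truncated problem.
Let \(\bar\kappa:=\min\{r,r^{1/8}\}\) and \(\underline\rho:=(1-x)_+^2\), where \(x=10r^{-7/4}\).
Where \(x<1\) we have \(r^2>13\) and
\[
\Delta\underline\rho=\frac{49}{8r^2}x(2x-1)\geq-\frac{x}{2}\underline\rho,\qquad
\frac{1+\bar\kappa^2}{r^2}\leq\frac x5,\qquad1-\underline\rho^2\geq x.
\]
Hence \(\underline\rho\) is a subsolution of the first equation in \eqref{ode} whenever \(0\leq\kappa\leq\bar\kappa\).

Consider the closed convex set of pairs \((\rho,\kappa)\in C([0,R_q])^2\) with \(\underline\rho\leq\rho\leq1\) and \(0\leq\kappa\leq\bar\kappa\).
We map such a pair to \((\tilde\rho,\min\{\bar\kappa,\mathcal I[\tilde\rho]\})\), where
\[
-\tilde\rho''-\frac{\tilde\rho'}{r}+\Bigl(\frac{1+\kappa^2}{r^2}+2\Bigr)\tilde\rho=3\rho-\rho^3,\qquad
\tilde\rho(0)=0,\quad\tilde\rho(R_q)=1.
\]
Since \(3\rho-\rho^3\) is increasing on \([0,1]\), comparison gives \(\underline\rho\leq\tilde\rho\leq\min\{1,3\sqrt r\}\).
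Moreover \(\tilde\rho\) lies above the solution with \(\kappa=\bar\kappa\) and zero right-hand side, which is positive for \(r>0\).
So the set is mapped into itself, and the image is equicontinuous.
The map is continuous by the uniqueness for the linear problem.
Schauder's theorem yields a fixed point \((\rho,\kappa)\).

The function \(\rho/r\) is a positive radial solution of an equation \(\Delta v=cv\) in \(\R^4\) with \(|c|\leq1\), its singularity at the origin being removable.
Harnack's inequality and \(\rho\geq\underline\rho\) show that \(\rho\) is comparable to \(\min\{r,1\}\), and \(|\rho'|\leq C\) for \(r\leq1\).
For \(r\geq1\) both \(1-\rho\) and \(\rho''+\rho'/r\) are \(O(r^{-7/4})\).
Interpolation on unit intervals gives (ii).

Next we remove the truncation.
Let \([0,r_*]\) be the largest interval on which \(\mathcal I[\rho]\leq\bar\kappa\).
Since \(\mathcal I[\rho]\leq Cqr^2\) for \(r\leq1\), we have \(r_*\geq1\) for small \(q\).
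On this interval \eqref{ode} holds, and \(J:=\rho^2\kappa+qr\rho\rho'\) satisfies
\begin{equation}\label{J}
rJ'=q\bigl((1+\kappa^2)\rho^2+r^2\rho'^2\bigr).
\end{equation}
For \(r\geq1\) we have \(J=\kappa+O(r^{-3/4})\), so the right-hand side is \(q(1+J^2+O(r^{-5/8}))\).
Therefore
\begin{equation}\label{atan}
r(\arctan J)'=q\bigl(1+O(r^{-5/8})\bigr),\qquad|q^{-1}\arctan J-\log r|\leq C_0
\end{equation}
on \([1,r_*]\).
We choose \(\Lambda_0:=C_0+2\), so that \(\arctan J\leq\pi/2-2q\).
Distinguishing \(|x|\leq1\) from \(|x|>1\), one sees that
\begin{equation}\label{sec}
\frac1{\cos x}\leq\min\Bigl\{2+\frac{|x|}{q},\ \frac1q\Bigr\}\qquad\mbox{for}\ |x|\leq\frac\pi2-2q.
\end{equation}
Hence \(\kappa\leq C(J+q)\leq Cq(1+\log r)^2<\bar\kappa\) on \([1,r_*]\) for small \(q\), which implies \(r_*=R_q\).

Thus \(S\) is a bounded solution of (AE) off the origin, and so it is smooth.
As \(q\to0\), \(\chi\) tends to zero locally uniformly.
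Elliptic estimates, the bound \(\rho\geq\underline\rho\) and the uniqueness in (V1) give \(S\to U\).
Put \(c_q:=q^{-1}\arctan J(R_q)-\log R_q\).
Then \eqref{J}, \eqref{atan} and dominated convergence yield \(c_q\to c_*\).

Finally let \(J_0:=\tan(q(\log r+c_q))\).
By \eqref{atan} and \eqref{sec},
\[
|J-J_0|\leq Cq(1+\log r)^2r^{-5/8}\leq Cr^{-1/2},\qquad q|J|+q|J_0|\leq2.
\]
Since \(r\Pi'=J_0-J/\rho^2\) and \(r(r\Pi')'=q(J_0^2-J^2)+O(r^{-5/8})\), we obtain (iii).
\end{proof}

The first step in the next proof adapts the argument of Colding \& Minicozzi \cite{CM} for ancient caloric functions.

\begin{Lem}[Liouville Theorem]\label{liou}
Let \(b_0,b_1,b_2\in L^\infty(-\infty,0)\) be real, and let \(z\) be a continuous solution of
\[
\partial_tz=\cL z+\sum_{l=0}^2b_l(t)Z_l\quad\mbox{in}\ \R^2\times(-\infty,0].
\]
Assume that \(|z|\leq C(1+|y|)\) and \(\int\xi(|y|)(z,Z_l)\,dy=0\) for all \(l\) and \(t\).
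Then \(z=0\).
\end{Lem}

\begin{proof}
Let \(Q_s:=B_s\times(-s^2,0)\) with \(s\geq1\), and let \(\partial_tw=\cL w\).
Put \(\tilde w:=\xi(|y|/s)\xi(|t|/s^2)w\).
By Caccioppoli's inequality, \(F:=(\partial_t-\cL)\tilde w\) satisfies \(\|F\|_{L^2}\leq Cs^{-1}\|w\|_{L^2(Q_{3s})}\).
We multiply this equation by \(\partial_t\tilde w\), integrate and use (V2).
This gives \(\|\partial_t\tilde w\|_{L^2}\leq\|F\|_{L^2}\), so that
\begin{equation}\label{cacc}
\|\partial_tw\|_{L^2(Q_s)}\leq Cs^{-1}\|w\|_{L^2(Q_{3s})}.
\end{equation}

The function \(w:=z-\sum_l(\int_0^tb_l)Z_l\) solves \(\partial_tw=\cL w\), and \(\|w\|_{L^2(Q_s)}\leq Cs^4\).
Applying \eqref{cacc} five times and letting \(s\to\infty\), we find that \(w\) is a polynomial in \(t\).
The matrix \((\int\xi(Z_l,Z_{l'})\,dy)\) is invertible, so the orthogonality conditions show that the \(b_l\) and \(z\) are polynomials in \(t\) too.
They are bounded in \(t\), and hence independent of \(t\).

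Thus \(\cL z=-\sum_lb_lZ_l\).
We test this equation with \(\xi(|y|/s)Z_0\) and use \(\cL Z_0=0\).
The left-hand side is \(O(s)\), and the terms with \(b_1,b_2\) vanish by parity.
So \(|b_0|s^2\leq Cs\) and \(b_0=0\).
Testing with \(\xi(|y|/s)(b_1Z_1+b_2Z_2)\) gives in the same way \((b_1^2+b_2^2)\log s\leq C\).
Hence \(\cL z=0\).

Each Fourier component of \(z\) is a smooth solution of at most linear growth.
It has the form \(e^{i\theta}(A(r)\cos(\nu\theta-\theta_0)-iB(r)\sin(\nu\theta-\theta_0))\), with an integer \(\nu\geq0\) and \(\theta_0\in\{0,\pi/2\}\), where
\[
\begin{aligned}
A''+\frac{A'}{r}-\frac{1+\nu^2}{r^2}A+\frac{2\nu}{r^2}B+(1-3f^2)A&=0,\\
B''+\frac{B'}{r}-\frac{1+\nu^2}{r^2}B+\frac{2\nu}{r^2}A+(1-f^2)B&=0.
\end{aligned}
\]
Comparison with \(C/r+\delta r^2\), \(\delta\downarrow0\), in the first equation gives \(A=O(1/r)\), and then \(A'=O(1/r)\).
If \(\nu=0\), then \(B\) is a multiple of \(f\).
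If \(\nu\geq1\), then \(B''+B'/r-\nu^2B/r^2=O(r^{-3})\) by (V1).
Hence \(B=cr^\nu+O(r^{-1}\log r)\), and this expansion may be differentiated once.
For \(\nu\geq2\) the growth condition forces \(c=0\).
For \(\nu=1\) the pair \((f',f/r)\) is also a solution, so
\[
r(f'A'-f''A)+r\bigl((f/r)B'-(f/r)'B\bigr)
\]
is constant.
It vanishes at \(r=0\) and tends to \(2c\) at infinity, so again \(c=0\).
Every component is therefore bounded.
By (V3) and the orthogonality conditions, \(z=0\).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T1} (A Priori Estimates)}
Let \(u\) be a solution with well-prepared datum.
A reflection of the plane preserves the equation and changes the signs of \(d_j\) and \(\nabla^\perp\).
We use reflected coordinates near each centre with \(d_j=-1\), and so write all local computations for \(d_j=1\).

The argument involves two large parameters \(R\) and \(K\), which are fixed in Section 5.
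In this section \(C\) depends only on the objects fixed in Section 2, whereas \(C_K\) may also depend on \(R\) and \(K\).
We take \(\ep\) below a threshold that depends on \(R\) and \(K\), but not on the datum or on the length of the time interval.

Near the centres we write
\[
W_j(y,t):=e^{-i\alpha_j(t)}u(a_j(t)+\ep y,t)=S(y)+z_j(y,t).
\]
Then
\begin{equation}\label{zeq}
\begin{aligned}
\ep^2\partial_tz_j=\Delta z_j&+(1+iq)\bigl\{(1-|W_j|^2)W_j-(1-|S|^2)S\bigr\}\\
&+\ep\dot a_j\cdot\nabla W_j-i\ep^2\dot\alpha_jW_j.
\end{aligned}
\end{equation}
We set \(a(0)=a^0\) and \(\alpha_j(0)=\alpha_j^*(a^0)+\psi_0(a_j^0)\), and we require that
\begin{equation}\label{orth}
\int\xi(|y|)\bigl(z_j(y,t)-z_j(y,0),Z_l\bigr)\,dy=0,\qquad l=0,1,2.
\end{equation}
By the implicit function theorem, this determines \(a_j(t)\) and \(\alpha_j(t)\) as long as \(z_j\) is small in \(C^1(B_2)\).

From now on \(\rb\), \(\Theta\) and \(u_*\) are evaluated at \(a=a(t)\).
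In the outer region \(D_t:=\{x\in\overline\Omega:\rb\geq R\ep\}\) we write
\[
u=u_*\exp\bigl(\sigma+i(\psi+q\sigma)\bigr)
\]
with real \(\sigma\) and \(\psi\).
They are single valued at \(t=0\), and remain so while \(u\neq0\) in \(D_t\).
Both satisfy the Neumann condition.
We put
\[
L:=\log(\rb/\ep)+c_q,\quad H:=\cos(qL),\quad H_0:=H|_{\rb=r_0},\quad\hat H:=\frac H{H_0},\quad m:=\frac q{H_0}.
\]
For large \(R\), Proposition \ref{core} and \eqref{sec} give in \(D_t\)
\begin{equation}\label{LH}
L\geq10,\qquad qL\leq\frac\pi2-2q,\qquad\frac1H\leq CL,\qquad q\leq\frac qH\leq m\leq1.
\end{equation}

For \(T\geq0\) we define
\[
\begin{aligned}
M&:=\sup_{0\leq t\leq T}\ \max_j\ \ep^{-1}\|z_j(\cdot,t)\|_{C^1(B_{2R})},\\
N&:=\sup_{0\leq t\leq T}\ \sup_{D_t}\Bigl\{\frac HL|\nabla\psi|+\Bigl(\frac\rb\ep\Bigr)^{1/2}\Bigl(\frac{|\sigma|}\ep+|\nabla\sigma|\Bigr)\Bigr\},\\
X&:=M+N+q,\qquad Y:=R^{1/2}M+R^{-1/6}N+q.
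\end{aligned}
\]
Throughout this section we assume that the decomposition exists on \([0,T]\) and that
\begin{equation}
\tag*{(B)}
a([0,T])\subset\cK,\qquad M+N\leq Kq.
\end{equation}
In particular \(X\leq1\) and \(R^{-1/6}X\leq Y\leq1\).

Testing \eqref{zeq} with \(\xi Z_l\) and using \eqref{orth}, we get
\begin{equation}\label{vel}
|\dot a_j|+\ep|\dot\alpha_j|\leq CM.
\end{equation}
Near \(a_j\), the quotient \(u/u_*\) equals \(1+z_j/S\) times a factor of modulus one that depends only on \(t\).
Hence
\begin{equation}\label{overlap}
\ep^{-1}|\sigma|+|\nabla\sigma|+|\nabla\psi|\leq CM\qquad\mbox{for}\ R\ep\leq\rb\leq2R\ep.
\end{equation}
By \eqref{wp}, we have at \(t=0\)
\begin{equation}\label{init}
\begin{gathered}
H|\nabla\psi|\leq CqL,\qquad\ep^{-1}|\sigma|+|\nabla\sigma|\leq Cq(\ep/\rb)^{1/2},\\
z_j=O(\ep q)\ \mbox{in}\ C^1\ \mbox{on every fixed ball}.
\end{gathered}
\end{equation}

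We next write the equations in \(D_t\).
If \(u=e^{P+i\phi}\) and \(\varphi:=\phi-qP\), then (CGL) becomes
\begin{align}
\label{Peq}
\partial_tP&=\Delta P+|\nabla P|^2-|\nabla\phi|^2+\ep^{-2}(1-e^{2P}),\\
\label{pheq}
\partial_t\varphi&=\Delta\varphi+q|\nabla\varphi|^2+(1+q^2)\bigl(2\nabla P\cdot\nabla\varphi+q|\nabla P|^2\bigr).
\end{align}
Let \(P_*,\phi_*,\varphi_*\) be the corresponding functions for \(u_*\).
For them both right-hand sides vanish where \(r\leq r_0/2\).
We have \(\varphi_*=\Phi+\Pi_*\), where
\[
\Phi:=\Theta+q^{-1}\log H,\qquad\Pi_*:=\Pi(\rb/\ep).
\]
Proposition \ref{core}, \eqref{LH} and the definition of \(N\) yield
\begin{equation}\label{ref}
\begin{gathered}
|\nabla P_*|+|\nabla\Pi_*|+\rb|\nabla^2\Pi_*|\leq\frac C\rb\Bigl(\frac\ep\rb\Bigr)^{1/2},\\
|\nabla\Phi|\leq\frac{CL}\rb,\qquad|\nabla\psi|\leq CNL^2.
\end{gathered}
\end{equation}
By \eqref{vel}, the time derivatives of \(P_*,\Pi_*,\Phi\) obey the bounds for their gradients multiplied by \(CM\).

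\begin{Lem}[Amplitude Estimate]\label{amp}
Under (B) we have \(\ep^{-1}|\sigma|+|\nabla\sigma|\leq CY(\ep/\rb)^{1/2}\) in \(D_t\) for \(0\leq t\leq T\).
\end{Lem}

\begin{proof}
Let \(\mathcal R\) be the right-hand side of \eqref{Peq} for \(u_*\).
It vanishes for \(r\leq r_0/2\), and it is \(O(\ep^{-1/4})\) elsewhere by Proposition \ref{core}.
With \(c:=e^{2P_*}(e^{2\sigma}-1)/\sigma\in[1,3]\) we have
\[
\begin{aligned}
\partial_t\sigma-\Delta\sigma+\frac{c}{\ep^2}\sigma=\mathcal R&-\partial_tP_*+\nabla\sigma\cdot\nabla(2P_*+\sigma)\\
&-\nabla(\psi+q\sigma)\cdot\nabla(2\phi_*+\psi+q\sigma).
\end{aligned}
\]
By \eqref{ref}, the right-hand side is bounded by
\[
|\mathcal R|+\frac{CXL^4}{\rb}\leq\frac{CX}{\ep}\Bigl(\frac\ep\rb\Bigr)^{2/3}\leq\frac{CY}{\ep}\Bigl(\frac\ep\rb\Bigr)^{1/2}.
\]
The function \(\bar\sigma:=Y\ep(\ep/\rb)^{1/2}\) satisfies the Neumann condition, and \((\partial_t-\Delta+c\ep^{-2})\bar\sigma\geq\frac12\ep^{-2}\bar\sigma\) for large \(R\).
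By \eqref{overlap}, \eqref{init} and the maximum principle, \(|\sigma|\leq C\bar\sigma\).
The gradient bound follows from (P) at scale \(\ep\) where \(\rb\geq2R\ep\), and from \eqref{overlap} elsewhere.
\end{proof}

We turn to the phase and define \(E\) by
\[
(\partial_t-\Delta)(\Phi+\psi)=q|\nabla(\Phi+\psi)|^2+E.
\]
The function
\[
F:=\Delta\Phi+q|\nabla\Phi|^2=\Delta\Theta+q|\nabla\Theta|^2+2\nabla\Theta\cdot\frac{\nabla H}{H}+\frac{\Delta H}{qH}
\]
vanishes for \(r\leq r_0/2\).
By \eqref{pheq}, \(E\) is the sum of three terms.
The first is the right-hand side of \eqref{pheq} for \(u_*\), minus \(F\); it vanishes for \(r\leq r_0/2\) and is \(O(\ep^{1/2}\ell)\) elsewhere.
The second is \(2q\nabla\Pi_*\cdot\nabla\psi-\partial_t\Pi_*\).
The third is the difference between the values of the last term of \eqref{pheq} for \(u\) and for \(u_*\).
By \eqref{ref}, the second and third terms are bounded by \(CXL^2\rb^{-1}(\ep/\rb)^{1/2}\).
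The Cole-Hopf transformation now gives
\begin{equation}\label{CH}
(\partial_t-\Delta-qE)\bigl(e^{q\Theta}He^{q\psi}\bigr)=0,\qquad|E|\leq\frac{CX}\rb\Bigl(\frac\ep\rb\Bigr)^{1/3}.
\end{equation}

Let \(B(t)\) be the mean of \(e^{q\psi}\) with respect to the weight \(w:=(1-\xi(\rb/(R\ep)))\hat H^2\).
We define \(k\), \(g\) and \(\lambda\) by
\[
k:=\frac{e^{q\psi}}{B}=1+mg,\qquad\lambda:=\frac{\dot B}{mB}.
\]

To describe their limits, put \(\Gamma:=\log(r_0/\rb)\).
By \eqref{regime}, we have \(H_0\to\cos\tau\) and \(m\to m_*:=1/(\Lambda-\log r_0)\), where \(m_*=0\) if \(\Lambda=+\infty\).
Since \(\nabla\hat H=m\sin(qL)\nabla\Gamma\), we have \(1\leq\hat H\leq1+\Gamma\) and
\begin{equation}\label{lim}
\hat H\to\cH:=1+m_*\Gamma,\qquad H_0F\to V:=\cos\tau\,\Delta\Theta+\sin\tau\,\frac{\Delta\Gamma}{\cH}.
\end{equation}
Here the Laplacians are taken pointwise off the centres, and the second limit is uniform.
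If \(m_*=0\), we set
\[
g_*:=\cos\tau\,(\Theta^0-\Theta)+\sin\tau\,(G-\Gamma),\qquad k_*:=1,\qquad\lambda_*:=\frac{2\pi n\sin\tau}{|\Omega|},
\]
with the additive constant in \(G\) chosen so that \(\int g_*=0\).
If \(m_*>0\), then \(\cH=m_*(\Lambda-\log\rb)\), and we set
\[
k_*:=\frac G\cH,\qquad g_*:=\frac{k_*-1}{m_*},\qquad\lambda_*:=\frac\mu{m_*},
\]
with the factor in \(G\) chosen so that \(\int\cH^2g_*=0\).
By \eqref{G2}, \(k_*\) is then Lipschitz and positive on \(\overline\Omega\), and \(k_*(a_j)=\beta_j/m_*\).

\begin{Lem}[First Phase Estimate]\label{ph1}
Assume (B).
\begin{enumerate}
\item We have \(|\lambda|+|g|+|\log k|\leq C\).
For each \(\delta>0\) and small \(\ep\), we have \(|\nabla g|\leq C_\delta\) where \(\rb\geq\delta\), with \(C_\delta\) independent of \(R,K,T\).
\item Let \(R,K\) be fixed, let \(T=t_\ep\to\infty\) and \(a(t_\ep)\to a\).
Then, uniformly for \(t\in[t_\ep-1,t_\ep]\), we have \(g\to g_*(\cdot;a)\) uniformly on \(D_t\), and in \(C^1\) away from the centres.
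Moreover \(\int_{t_\ep-1}^{t_\ep}\lambda\,dt\to\lambda_*\).
\end{enumerate}
\end{Lem}

\begin{proof}
By (B) and \eqref{LH}, \(|\nabla\log k|\leq2Km\).
Since \(k\) has weighted mean one, \(|g|+|\nabla g|+|\log k|\leq C_K\).
Equation \eqref{CH} gives
\begin{equation}\label{geq}
\partial_tg=\hat H^{-2}\operatorname{div}(\hat H^2\nabla g)+(H_0F-\lambda)k+E_0,
\end{equation}
where \(mE_0=2q\nabla\Theta\cdot\nabla k+(qE-q\partial_t\Theta-\partial_t\log H)k\).
By \eqref{LH} and \eqref{vel}, \(|E_0|\leq C_Kq/\rb\).
Let \(\zeta\) be Lipschitz on \(\overline\Omega\).
Multiplying \eqref{geq} by \(w\zeta\), we get
\begin{equation}\label{weak}
\frac{d}{dt}\int wg\zeta=\int w\bigl\{-\nabla g\cdot\nabla\zeta+(H_0F-\lambda)k\zeta\bigr\}+O\bigl(C_Kq\|\zeta\|_\infty\bigr).
\end{equation}
Here we used \(\int|\partial_tw|\leq C_Kq\) and the fact that the gradient of the cut-off in \(w\) contributes \(O(C_K\ep\ell^2)\).
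Taking \(\zeta=1\) and using \(\int wg=0\) and \(k>0\), we obtain \(|\lambda|\leq\sup|H_0F|+1\leq C\).

Now fix \(R,K\) and take any sequence \(\ep\to0\) of solutions satisfying (B) on \([0,t_\ep]\).
Along a subsequence, \(t_\ep\to t_\infty\in[0,\infty]\) and \(a(t_\ep)\to a\).
By \eqref{vel}, the centres move by \(o(1)\) in bounded time.
The functions \(g(\cdot,t_\ep+\cdot)\) are uniformly Lipschitz in \(x\), and hence equicontinuous in \(t\) by \eqref{weak}.
So we may assume that they converge uniformly on bounded time intervals, and that \(\lambda(t_\ep+\cdot)\) converges weakly\(^*\).
With the same letters for the limits, we have \(k=1+m_*g\), \(\int\cH^2g=0\) and
\begin{equation}\label{limeq}
\frac{d}{dt}\int\cH^2g\zeta=\int\cH^2\bigl\{-\nabla g\cdot\nabla\zeta+(V-\lambda)k\zeta\bigr\}\quad\mbox{on}\ (-t_\infty,0).
\end{equation}
If \(t_\infty<\infty\), then \eqref{init} gives \(|g|+|\log k|\leq C\) at time \(-t_\infty\).

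Suppose that \(m_*=0\).
Then \(\lambda\) is the mean of \(V\), which is \(\lambda_*\), and \(-\Delta g_*=V-\lambda_*\) by \eqref{G1}.
Thus \(g-g_*\) is a bounded solution of the Neumann heat equation with mean zero.
It is bounded by \(C\) if \(t_\infty<\infty\), and it vanishes if \(t_\infty=\infty\).

Suppose that \(m_*>0\).
Then \(m_*V=\Delta\cH/\cH\), and by \eqref{G2} the pair \((g_*,\lambda_*)\) is a stationary solution of \eqref{limeq}.
We test the equation for \(k\) with \(k_*\zeta\), test the equation for \(k_*\) with \(k\zeta\), and subtract.
It follows that \(v:=(k/k_*)\exp\int_0^tm_*(\lambda-\lambda_*)\) satisfies
\[
\frac{d}{dt}\int G^2v\zeta=-\int G^2\nabla v\cdot\nabla\zeta.
\]
By the weak maximum principle, \(\max v/\min v\) is nonincreasing.
Since \(k\) has weighted mean one, this gives \(|g|+|\log k|\leq C\) if \(t_\infty<\infty\).
If \(t_\infty=\infty\), then \(v\) is bounded, because \(\int G^2v\) is constant and \(\max v/\min v\leq C_K\).
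Poincar\'e's inequality holds with the weight \(G^2\), since \(\inf G>0\) and \(G\in L^4\).
So the weighted variance of \(v\) decays exponentially, and \(v\) must be constant.
The normalization then gives \(g=g_*\) and \(\lambda=\lambda_*\).

In every case \(|g|+|\log k|\) is bounded in the limit independently of \(R\) and \(K\).
As the sequence was arbitrary, the first assertion of (i) follows.
We have also identified the limit in (ii).
The assertions on \(\nabla g\) follow by applying (P) to \eqref{geq}.
\end{proof}

It remains to estimate \(\nabla\psi\) between the scales \(\ep\) and \(1\).
Fix \(j\) and use polar coordinates \((r,\theta)\) moving with \(a_j(t)\), for \(R\ep\leq r\leq r_0/2\).
In these coordinates \(H\) depends only on \(r\).
Put \(h:=Hk/q\), and let \(\bar k(t)\) be the mean of \(k\) on the circle \(r=R\ep\).
By \eqref{CH},
\[
\begin{gathered}
\partial_th+\gamma h=\cA h+\dot a_j\cdot(\nabla h+qh\nabla\theta)+HkE,\\
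\cA:=\partial_r^2+\frac1r\partial_r+\frac1{r^2}(\partial_\theta+q)^2.
\end{gathered}
\]
Here \(\gamma(t):=m\lambda+q\frac d{dt}\alpha_j^*(a(t))\), and \(|\gamma|\leq\gamma_0\) with \(\gamma_0\) independent of \(R\) and \(K\).
We have
\[
\nabla h+qh\nabla\theta=\frac kr\,{\bf e}+kH\nabla\psi,\qquad{\bf e}:=-\sin(qL)e_r+\cos(qL)e_\theta.
\]
Moreover \(|k-\bar k|\leq C_Kr\), \(H|\nabla\psi|\leq C_K\), and \(C_K|\dot a_j|\leq1\) for small \(\ep\).
Therefore
\begin{equation}\label{heq}
\begin{gathered}
\partial_th+\gamma h=\cA h+\frac{\bar k}{r}\,\dot a_j\cdot{\bf e}+\tilde E,\\
|\tilde E|\leq\frac{C\cW}r,\qquad\cW:=Y\Bigl(\frac{R\ep}r\Bigr)^{1/3}+r^{1/3}.
\end{gathered}
\end{equation}

For a real function \(v(r,\theta)\), let \(v_0\) be its angular mean, let \(v_1:=\pi^{-1}\int_0^{2\pi}ve^{i\theta}d\theta\), and let \(v_\perp\) be the sum of its modes of order at least two.
On \(v_0\) and \(v_1\) the operator \(\cA\) acts as
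\[
\cA_0:=\partial_r^2+\frac1r\partial_r+\frac{q^2}{r^2},\qquad
\cA_1:=\partial_r^2+\frac1r\partial_r-\frac{(1+iq)^2}{r^2}.
\]
Let \(\Xi:=-rH'/H=q\tan(qL)\in[0,1]\), and put
\[
\mathcal D_0:=\partial_r+\frac\Xi r,\qquad\mathcal D_1:=\partial_r+\frac{1+iq}r.
\]
Using \(r\Xi'=q^2+\Xi^2\), one checks directly that
\begin{align}
\label{fac0}
\cA_0&=\Bigl(\partial_r+\frac{1-\Xi}r\Bigr)\mathcal D_0,&
\mathcal D_0\cA_0&=\Bigl(\cA_0-\frac{(1-\Xi)^2+\Xi^2+2q^2}{r^2}\Bigr)\mathcal D_0,\\
\label{fac1}
\cA_1&=\Bigl(\partial_r-\frac{iq}r\Bigr)\mathcal D_1,&
\mathcal D_1\cA_1&=\cA_0\mathcal D_1.
\end{align}
The velocity term in \eqref{heq} contains only the first mode.
With \(\dot a_j\) regarded as a complex number, we have
\begin{equation}\label{kill}
\Bigl(\frac{\dot a_j\cdot{\bf e}}r\Bigr)_1=-i\dot a_j\frac{e^{-iqL}}r,\qquad\mathcal D_1\Bigl(\frac{e^{-iqL}}r\Bigr)=0.
\end{equation}

The point of the next lemma is that \(Y\) is not multiplied by the logarithm \(L\).

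\begin{Lem}[Second Phase Estimate]\label{ph2}
Under (B) we have \(H|\nabla\psi|\leq C(Y+qL)\) in \(D_t\) for \(0\leq t\leq T\).
\end{Lem}

\begin{proof}
We first construct a barrier.
The function \(\cB_0:=\sin(qL)+Y\cos(qL)\) satisfies \(\cA_0\cB_0=0\) and is comparable to \(Y+qL\).
We also have \(r^{1/3}\leq CqL\), as is seen by considering \(r\geq\ep^{1/2}\) and \(r<\ep^{1/2}\) separately.
Hence \(\cW\leq\frac A2\cB_0\) for a constant \(A\) depending only on \(\tau\).
Put \(\cB:=A\cB_0-\cW\).
Then \(\cB\) is comparable to \(Y+qL\).
Moreover \(\cW\leq\cB\leq2A\), and \(\cB\geq3Aq\) because \(L\geq10\).
It follows that
\[
-\cA_0\cB=\cA_0\cW\geq\frac{\cW}{9r^2},\qquad r\cB'\leq Aq+\frac\cW3\leq\cB.
\]
Fix \(r_1\leq r_0/2\) with \(36A\gamma_0r_1^{5/3}\leq1\).
For \(R\ep\leq r\leq r_1\) we obtain
\begin{equation}\label{bar}
-(\cA_0+\gamma_0)\cB\geq\frac\cW{18r^2},\qquad
-\Bigl(\cA_0-\frac4{r^2}+\gamma_0\Bigr)(r\cB)\geq\frac\cW{18r}.
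\end{equation}

Next we replace \(\tilde E\) by a term that can be differentiated.
On the annulus \(R\ep<r<r_1\) we solve
\[
\partial_tp=\Delta p+\frac{2q}{r^2}\partial_\theta p-\frac4{r^2}p+\tilde E
\]
with zero initial and boundary values.
A multiple of \(r\cW\) is a supersolution, so \(|p|\leq Cr\cW\).
Then (P) at scale \(r\) gives \(|\nabla p|\leq C\cW\).
The function \(v:=h-p\) solves \eqref{heq} with \(\tilde E\) replaced by \(\hat E:=((4+q^2)r^{-2}-\gamma)p\), and
\[
|\hat E|+r|\nabla\hat E|\leq C\cW/r.
\]
Since \(H\nabla(h/H)=kH\nabla\psi\), we also have
\begin{equation}\label{vpsi}
\Bigl|\nabla v+\frac\Xi r\,v\,e_r-kH\nabla\psi\Bigr|\leq C\cW.
\end{equation}

We apply \(\mathcal D_0\) to the equation for \(v_0\) and \(\mathcal D_1\) to the equation for \(v_1\).
By \eqref{fac0}--\eqref{kill}, each of the functions \(\eta=|\mathcal D_0v_0|\) and \(\eta=|\mathcal D_1v_1|\) satisfies, where it is positive,
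\[
\partial_t\eta\leq(\cA_0+\gamma_0)\eta+C\cW/r^2.
\]
We multiply the equation for \(v_\perp\) by \(v_\perp\) and integrate in \(\theta\).
The skew-symmetric term \(2qr^{-2}\partial_\theta\) drops out.
Hence \(\eta_\perp:=\|v_\perp\|_{L^2(d\theta)}\) satisfies, where it is positive,
\[
\partial_t\eta_\perp\leq\Bigl(\cA_0-\frac4{r^2}+\gamma_0\Bigr)\eta_\perp+C\cW/r.
\]

On the parabolic boundary of the annulus we have \(H|\nabla\psi|\leq C\cB\).
At \(r=R\ep\) this is \eqref{overlap}, and at \(t=0\) it is \eqref{init}.
At \(r=r_1\) it follows from Lemma \ref{ph1}(i), because \(kH\nabla\psi=\hat H\nabla g\) and \(qL\geq\tau/2\) there.
By \eqref{vpsi}, the bounds
\begin{equation}\label{modes}
|\mathcal D_0v_0|+|\mathcal D_1v_1|\leq C\cB,\qquad\eta_\perp\leq Cr\cB
\end{equation}
therefore hold on the parabolic boundary, and so does \(|v_1|\leq Cr\cB\).
By \eqref{bar} and the comparison principle, \eqref{modes} holds in the whole annulus.

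Integrating \((r^{1+iq}v_1)'=r^{1+iq}\mathcal D_1v_1\) from \(R\ep\), we get \(|v_1|+r|v_1'|\leq Cr\cB\).
For \(2R\ep\leq r\leq r_1/2\), estimate (P) at scale \(r\), together with \eqref{init} and \eqref{vpsi} at \(t=0\), gives \(|v_\perp|+r|\nabla v_\perp|\leq Cr\cB\).
Now \eqref{vpsi} and \(k\geq1/C\) prove the lemma in this range.
For \(r\leq2R\ep\) it follows from \eqref{overlap}, and for \(r\geq r_1/2\) from Lemma \ref{ph1}(i).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T1} (Continuation)}
Lemmas \ref{amp} and \ref{ph2} give \(N\leq C_1Y\), with \(C_1\) independent of \(R\) and \(K\).
We now fix \(R\) so large that \(C_1R^{-1/6}\leq1/2\), and we let constants depend on \(R\).
Then (B) implies
\begin{equation}\label{NM}
N\leq C(M+q),\qquad H|\nabla\psi|\leq C(M+qL),
\end{equation}
with \(C\) independent of \(K\).

\begin{Lem}[Core Estimate]\label{close}
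If \(K\) is large enough and \(\ep\) is small depending on \(K\), then (B) implies \(M+N\leq Kq/2\).
\end{Lem}

\begin{proof}
Otherwise there is a sequence of solutions with \(K\to\infty\) and \(Kq/2<M+N\leq Kq\), along which \(\ep\) is so small that \eqref{NM} holds and \(Kq\to0\).
By \eqref{NM}, \(M/q\to\infty\).
Choose \(j\) and \(t_\ep\leq T\) at which \(M\) is attained, and set
\[
\tilde z(y,t):=\frac{z_j(y,t_\ep+\ep^2t)}{\ep M},\qquad-t_\ep/\ep^2\leq t\leq0.
\]
Then \(\|\tilde z(\cdot,0)\|_{C^1(B_{2R})}=1\).

On any fixed annulus \(R\leq|y|\leq R'\) we have \(H\to1\) and \(qL/M\to0\).
So \eqref{NM} eventually gives \(|\nabla_y\log(W_j/S)|\leq C\ep M\) there.
Integrating from \(|y|=R\), we find that eventually \(|\tilde z|\leq C(1+|y|)\) on \(B_{R'}\), with \(C\) independent of \(R'\).

We divide \eqref{zeq} by \(\ep M\).
The coefficients \(\dot a_j/M\) and \(\ep\dot\alpha_j/M\) are bounded by \eqref{vel}.
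By \eqref{init}, the initial values of \(\tilde z\) tend to zero in \(C^1_{\rm loc}\).
By (P) and Proposition \ref{core}(i), a subsequence converges locally uniformly, together with its spatial gradient, to a solution \(z\) of the equation in Lemma \ref{liou}.
If \(t_\ep/\ep^2\) stays bounded, then \(z\) vanishes at its initial time, and we extend \(z\) and the \(b_l\) by zero to the past.
The limit has at most linear growth, and \eqref{orth} gives the orthogonality conditions.
Hence \(z=0\) by Lemma \ref{liou}.
This contradicts \(\|z(\cdot,0)\|_{C^1(B_{2R})}=1\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix \(K\) so large that Lemma \ref{close} applies and that, by \eqref{init}, (B) holds for \(T=0\).
The quantities \(M\) and \(N\) are continuous in \(T\).
While (B) holds, \(z_j\) is small and \(u\neq0\) in \(D_t\), so the decomposition can be continued.
By Lemma \ref{close}, (B) therefore holds up to the first time \(T_\ep\in(0,\infty]\) at which \(a^\ep(t):=a(t)\) reaches \(\partial\cK\).
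This gives (iii), and \eqref{vel} gives (ii).

The zeros of \(u\) lie outside \(D_t\).
On \(B_{2R}\) we have \(|S(y)|\geq|y|/C\) and \(|z_j|\leq K\ep q\), so every zero of \(W_j\) there satisfies \(|y|\leq C\ep q\).
Moreover \(W_j\) is \(C^1\)-close to \(U\), which has a nondegenerate zero at the origin.
Hence there is exactly one such zero, and its degree is that of \(U\).
This proves (i).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T2}}
From now on \(R\) and \(K\) are fixed, so that \(Y\leq Cq\).
We first compute the displacement over a unit time interval.

\begin{Lem}\label{unit}
Let \(t_\ep<T_\ep\), \(t_\ep\to\infty\) and \(a^\ep(t_\ep)\to a\).
Then
\[
\frac{a^\ep(t_\ep)-a^\ep(t_\ep-1)}{q}\to\cV(a).
\]
\end{Lem}

\begin{proof}
We may assume that \(d_j=1\).
By \eqref{heq}, \eqref{fac1} and \eqref{kill},
\[
e^{-iqL}(\partial_t+\gamma)h_1=\partial_r\bigl(e^{-iqL}\mathcal D_1h_1\bigr)-i\bar k\,\dot a_j^\ep\,\frac{e^{-2iqL}}r+O\Bigl(\frac\cW r\Bigr).
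\]
Lemma \ref{ph2} gives \(|h_1|/r+|\mathcal D_1h_1|\leq CqL\), which is \(O(q)\) at \(r=R\ep\).
Fix a small \(\delta>0\) and integrate over \(R\ep<r<\delta\) and \(t_\ep-1<t<t_\ep\).
The left-hand side contributes \(O(\delta^2)\), and the last term contributes \(O(q+\delta^{1/3})\).
Furthermore \(qL\to\tau\) at \(r=\delta\), and
\[
q\int_{R\ep}^\delta e^{-2iqL}\frac{dr}r\to\int_0^\tau e^{-2ix}dx=e^{-i\tau}\sin\tau.
\]
By Lemma \ref{ph1}(ii), \(\bar k\to k_*(a_j)\) uniformly in \(t\), and \(h_1=(\hat Hg)_1\) converges to \((\cH g_*)_1\) in \(C^1\) near \(r=\delta\).
Since \(|\dot a^\ep_j|\leq Cq\), we obtain
\begin{equation}\label{disp}
\begin{aligned}
&i\,k_*(a_j)\sin\tau\ \frac{a_j^\ep(t_\ep)-a_j^\ep(t_\ep-1)}{q}\\
&\qquad=\Bigl(\partial_r+\frac1r\Bigr)(\cH g_*)_1\Big|_{r=\delta}+O(\delta^{1/3})+o(1).
\end{aligned}
\end{equation}

Put \(\Psi:=\cot\tau\,\vartheta_j+G_j\).
Near \(a_j\), the function \(\cH g_*\) differs from \(k_*(a_j)\sin\tau\,\Psi\) by a radial function.
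For \(m_*=0\) this is clear from the definition of \(g_*\).
For \(m_*>0\) it follows from \(\tau=\pi/2\), \(\cH g_*=(G-\cH)/m_*\) and \(k_*(a_j)=\beta_j/m_*\).
Since \(\Psi\) is of class \(C^1\),
\[
\Bigl(\partial_r+\frac1r\Bigr)\Psi_1=\frac1\pi\int_0^{2\pi}(\partial_1\Psi+i\partial_2\Psi)\,d\theta\to2\nabla\Psi(a_j)\qquad\mbox{as}\ r\to0.
\]
We let \(\ep\to0\) and then \(\delta\to0\) in \eqref{disp}.
The difference quotient tends to \(-2i\nabla\Psi(a_j)=-2\nabla^\perp\Psi(a_j)\), which is \(\cV_j(a)\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since \(\cK\) is compact, Lemma \ref{unit} shows that
\[
a^\ep(t)-a^\ep(t-1)=q\,\cV(a^\ep(t))+o(q)
\]
uniformly for \(q^{-1/2}\leq t<T_\ep\).
We sum over unit intervals and use \(|\dot a^\ep|\leq Cq\).
This gives
\[
a^\ep(s/q)=a^0+\int_0^s\cV\bigl(a^\ep(s'/q)\bigr)\,ds'+o(1)
\]
uniformly for \(s\leq T\) with \(s<qT_\ep\).
The field \(\cV\) is Lipschitz on \(\cK\), so Gronwall's inequality yields \(a^\ep(s/q)-a(s)=o(1)\) in the same range.
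The trajectory \(a([0,T])\) has positive distance from \(\partial\cK\).
By Theorem \ref{T1}(iii), it follows that \(qT_\ep>T\) for small \(\ep\).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{T3}}
The result follows from Lemma \ref{ph1} by undoing the Cole-Hopf transformation.

\begin{proof}[Proof of Theorem \ref{T3}]
We have
\[
\phi=\Theta+q^{-1}\log(HkB)+\Pi_*+qP.
\]
Away from the centres, the gradient of \(\Pi_*+qP\) and its increment over unit time tend to zero, by \eqref{ref} and Lemma \ref{amp}.
By \eqref{vel}, the increment of \(H_0\Phi\) over unit time is \(O(q)\).
Since \(H_0/q=1/m\), Lemma \ref{ph1}(ii) gives
\[
H_0\nabla\phi(\cdot,t_\ep)\to\cos\tau\,\nabla\Theta+\sin\tau\,\frac{\nabla\Gamma}\cH+\frac{\nabla g_*}{k_*},\qquad
H_0\,\omega_\ep\to\lambda_*.
\]
If \(m_*=0\), the first limit equals \(\cos\tau\,\nabla\Theta^0+\sin\tau\,\nabla G\), and \(\cos(q\ell)/H_0=1+O(m)\to1\).
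This proves (i).
If \(m_*>0\), we multiply both relations by \(m=q/H_0\).
The limits become \(\nabla\log(\cH k_*)=\nabla\log G\) and \(m_*\lambda_*=\mu\), which proves (ii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
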